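\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\def\Z{\mathbb{Z}}\def\N{\mathbb{N}}\def\R{\mathbb{R}}
\def\P{\mathbb{P}}\def\Q{\mathbb{Q}}\def\e{\epsilon}\def\one{\mathbf{1}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\title{The Erd\H{o}s--Lehner law for partitions of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest part of a uniformly random partition of $n$ has Gumbel fluctuations. So does the largest part of a plane partition, where this law is one end of the Gumbel to Tracy--Widom interpolation at the hard edge of Muttalib--Borodin processes. The known proofs rest on exact formulas, which are not available for solid partitions or beyond. We prove the Gumbel law in every dimension $d$, for both the uniform and the $q^{\rm volume}$ measure. More precisely, the longest rows along the $d+1$ axes converge to $d+1$ independent Poisson processes. As a consequence, the number $p_d(n)$ of $d$-dimensional partitions of $n$ satisfies $p_d(n+1)/p_d(n)-1\sim(v_d/n)^{1/(d+1)}$, where $v_d$ is the volume of a Wulff body.
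\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.}
In 1941 Erd\H{o}s and Lehner~\cite{EL} proved that the largest part $Y_1$ of a uniformly random partition of $n$ satisfies
\begin{equation}
\lim_{n\to\infty}\P\left(\e Y_1+\log\e\le t\right)=e^{-e^{-t}},\qquad \e=\pi/\sqrt{6n}.
\end{equation}
Betea and Occelli~\cite{BO} studied the same statistic for plane partitions, as the hard edge of a discrete Muttalib--Borodin process. For the weight $q^{{\rm volume}+\alpha\,{\rm trace}}$ with $q=e^{-\e}\to1$, they showed that $\e Y_1+2\log\e$ has a limit law given by a Fredholm determinant of the Bessel kernel. This law is Gumbel at $\alpha=0$ and becomes Tracy--Widom as $\alpha\to\infty$ (see also~\cite{Joh}). They point out that they lack a good explanation for the Gumbel law, a law of independent maxima, in such a correlated system.

In this paper we give an explanation which uses no integrability, and we turn it into a proof in every dimension. For $d\ge3$ MacMahon's conjectured product formula is false~\cite{ABMM}, and no generating function or determinantal structure is known.

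\paragraph{Related work.}
The joint law of the largest parts for $d=1$ is due to Fristedt~\cite{Fri}. The case $d=2$ is treated by Pittel~\cite{Pit}; see also~\cite{VY,Mut} for Gumbel laws under multiplicative measures. Ratio asymptotics for one-dimensional partition functions go back to Bateman and Erd\H{o}s~\cite{BE}. For $d\ge3$ there are bounds on $\log p_d(n)$~\cite{BPA,Yel} and simulations~\cite{DG,Mon}, but we know of no earlier limit law for the largest part.

One input of our proof is a limit shape estimate. It follows the variational approach of~\cite{CKP,CK,She,Lam}, and the variational problem is solved by Shlosman's construction~\cite{Shl}. We include a proof because we need an unbounded domain and a power-saving error. The comparison of order-reversing maps with linear extensions comes from Stanley's theory of $P$-partitions~\cite{Sta}. For correlation inequalities in that setting see~\cite{CP}.

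\paragraph{Main contributions.}
For every $d$:
\begin{itemize}
\item we find the joint limit law of the longest rows of a uniform $d$-dimensional partition of $n$ along all axes (Theorem~\ref{thm:main});
\item we obtain the same law under the $q^{\rm volume}$ measure (Theorem~\ref{thm:boltz});
\item we find the asymptotics of $p_d(n+1)/p_d(n)-1$ (Theorem~\ref{thm:ratio}).
\end{itemize}
The two constants in these results are characterized through the surface tension. We do not evaluate them for $d\ge3$.

\paragraph{Outline.}
Section~\ref{sec:main} states the theorems and the two estimates they rest on. These estimates are proved in Sections~\ref{sec:shape} and~\ref{sec:thin}, and the theorems in Section~\ref{sec:tip}. Section~\ref{sec:concl} lists open questions.

\paragraph{Notations.}
We write $\N=\{0,1,\dots\}$, $D=d+1$ and $\one=(1,\dots,1)\in\R^d$. Orders are coordinatewise, and ``decreasing'' means weakly decreasing. A \emph{down-set} of a poset contains, with each element, all smaller ones. We identify a set of cells $x\in\N^D$ with the union of the cubes $x+[0,1)^D$, and $|\cdot|$ denotes cardinality or volume.

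Constants $c,C>0$ may change from line to line, and never depend on $n$, $\e$ or the scale $\ell$ below. Throughout, $\e$ is small and $\ell$ is large. \emph{With overwhelming probability} means with probability $1-O(\e^A)$ for every $A$.

We use the following two inequalities, due to Ahlswede--Daykin~\cite{AD} and Klartag--Lehec~\cite{KL} respectively; see~\cite[Thms.~1.1 and~1.2]{HKS} for both as stated here. Let $f,g,h,k:\Z^N\to[0,\infty)$. Then $\sum f\sum g\le\sum h\sum k$ if either of the following holds for all $x,y$:
\begin{align}
f(x)g(y)&\le h(x\wedge y)\,k(x\vee y),\label{AD}\\
f(x)g(y)&\le h\left(\left\lfloor\tfrac{x+y}2\right\rfloor\right)k\left(\left\lceil\tfrac{x+y}2\right\rceil\right).\label{KL}
\end{align}
By truncation, the first applies to finite down-sets of a countable poset. It implies the FKG inequality for the weight $q^{|K|}$ on such down-sets.

\section{Main results}\label{sec:main}

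\subsection{The largest parts}

A \emph{$d$-dimensional partition} is a decreasing, finitely supported map $\Lambda:\N^d\to\N$. Its diagram $K=\{(x,h):h<\Lambda_x\}$ is a finite down-set of $\N^D$. Let $p(n)=p_d(n)$ be the number of partitions with $|K|=n$. It is nondecreasing in $n$, since one can always add $1$ to $\Lambda_0$. Let $\P_n$ be the uniform measure on these partitions, and put
\begin{equation}
\Q_\e(K)=Z(\e)^{-1}e^{-\e|K|},\qquad Z(\e)=\sum_n p(n)e^{-\e n}.
\end{equation}
For $1\le i\le D$, let $Y^{(i)}_1\ge Y^{(i)}_2\ge\cdots$ be the numbers of cells of $K$ on the lines parallel to the $i$-th axis. Thus the $Y_k=Y^{(D)}_k$ are the entries of $\Lambda$ in decreasing order.

Let $\xi_k=-\log(E_1+\dots+E_k)$, with $E_j$ iid standard exponentials. These are the points of a Poisson process of intensity $e^{-t}dt$. The constants $v_d,c_d\in(0,\infty)$ are defined in~\eqref{consts} below, and
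\begin{equation}
\e_n=(v_d/n)^{1/D}.
\end{equation}

\begin{thm}\label{thm:main}
Fix $d\ge1$ and let $\e=\e_n$. Under $\P_n$, as $n\to\infty$, the $D$ sequences
\begin{equation}\label{seq}
\left(\e Y^{(i)}_k-\log(c_d\,\e^{-d})\right)_{k\ge1},\qquad 1\le i\le D,
\end{equation}
converge jointly, in finite-dimensional distributions, to $D$ independent copies of $(\xi_k)_{k\ge1}$. In particular,
\[
\lim_{n\to\infty}\P_n\left(\e_nY_1+d\log\e_n-\log c_d\le t\right)=e^{-e^{-t}}.
\]
\end{thm}

\begin{thm}\label{thm:boltz}
The sequences~\eqref{seq} have the same limit under $\Q_\e$ as $\e\to0+$.
\end{thm}

\begin{thm}\label{thm:ratio}
For every $d\ge1$ we have $p_d(n+1)/p_d(n)=1+(1+o(1))\,\e_n$.
\end{thm}

\begin{rem}
The classical product formulas give $v_1=\zeta(2)$, $v_2=2\zeta(3)$ and $c_1=c_2=1$. For solid partitions, the simulations of~\cite{DG} and formula~\eqref{logp} suggest $v_3\approx3.49$.
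\end{rem}

\begin{rem}
Here is the reason for the Gumbel law. On a finite poset, give decreasing nonnegative \emph{real} maps $y$ the density proportional to $e^{-\sum y_x}$. Every linear extension contributes equally, so the sorted values of $y$ are those of iid exponentials, whatever the poset is. The constraints only decide where the values are placed. A trace weight destroys this symmetry. The work below consists in showing that the top of a large integer partition is close to such a real map, with the correct temperature and number of entries.
\end{rem}

\subsection{The constants and the two main estimates}

For $z\in\R^d$ let $\rho(z)=\max(0,-z_1,\dots,-z_d)$. Call a real function $\varphi$ on a subset of $\R^d$ \emph{admissible} if $\varphi(y)-\varphi(z)\le\rho(y-z)$ for all $y,z$. A \emph{height function} is an integer-valued admissible function on a subset of $\Z^d$. Admissible functions are $1$-Lipschitz in the sup norm. They are closed under minima, maxima and averages, and on $\Z^d$ also under $\lfloor\cdot\rfloor$ and $\lceil\cdot\rceil$.

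The \emph{slope} of $\varphi$ is the vector $s$ with $s_i=-\partial_i\varphi$ for $i\le d$ and $s_D=1-s_1-\dots-s_d$. It lies in the simplex $\Sigma=\{s\in[0,\infty)^D:\sum s_i=1\}$. The linear function of slope $s$ is $\pi_s(z)=-\sum_{i\le d}s_iz_i$.

Let $Q_\ell=\{0,\dots,\ell-1\}^d$. Let $\mathcal N_\ell(\varphi,r)$ be the number of height functions $H$ on $Q_\ell$ with $|H-\varphi|\le r$. With $\ell$ running through $\mathcal L=\{2^{2^k}:k\ge1\}$, put
\begin{equation}
\sigma_\ell(s)=\ell^{-d}\log\mathcal N_\ell(\pi_s,\sqrt\ell),\qquad \sigma(s)=\lim_{\ell\to\infty}\sigma_\ell(s).
\end{equation}
The \emph{Wulff body} is
\begin{equation}
K_*=\{x\in[0,\infty)^D:\ x\cdot s<d\,\sigma(s)\text{ for some }s\in\Sigma\}.
\end{equation}
Writing $\mu(t)=|K_*\cap\{x_D\ge t\}|$, we set
\begin{equation}\label{consts}
v=v_d=|K_*|,\qquad c_d=\lim_{t\to\infty}e^t\mu(t).
\end{equation}
The last limit is shown to exist in Section~\ref{sec:tip}. Finally, let $\Delta_\e(K)=|(\e K)\triangle K_*|$.

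\begin{prop}\label{prop:shape}
The limit $\sigma$ exists, and
\begin{equation}\label{geom}
K_*\subset\{x:e^{-x_i/d}+e^{-x_j/d}>1\text{ for all }i\ne j\},\qquad ce^{-t}\le\mu(t)\le Ce^{-t}\quad(t\ge0).
\end{equation}
There is $\kappa\in(0,1)$ such that
\begin{equation}\label{logp}
\log p(n)=\tfrac Dd\,v^{1/D}n^{d/D}+O\left(n^{(d-\kappa)/D}\right),
\end{equation}
and such that $\Delta_\e(K)\le\e^\kappa$ with overwhelming probability, both under $\Q_\e$ and under $\P_n$ with $\e=\e_n$.
\end{prop}

This estimate only sees volume. It does not exclude a long thin fin along a wall of the orthant, and such a fin could carry most of the cross-section near the tip. The next estimate excludes fins.

\begin{prop}\label{prop:thin}
For every $\theta>0$ there is $\delta>0$ with the following property. Under $\P_n$, with $\e=\e_n$ and with overwhelming probability, every cell $x\in K$ with $x_D\ge\theta\e^{-1}\log(1/\e)$ has $x_1,\dots,x_d<\e^{\delta-1}$.
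\end{prop}

\section{Proof of Proposition~\ref{prop:shape}}\label{sec:shape}

\subsection{The surface tension}

Put $u_i=e_i$ for $i\le d$ and $u_D=-\one$. To the \emph{$i$-edge} $(z,z+u_i)$ attach
\[
\chi_i(z)=H(z)-H(z+u_i)+1_{\{i=D\}}.
\]
An integer-valued function on $\Z^d$ is a height function exactly when all $\chi_i$ lie in $\{0,1\}$. An edge with $\chi_i=1$ is called \emph{marked}.

\begin{lem}\label{lem:ent}
If $i\ne j$ and $e^{-a}+e^{-b}=1$, then $\sigma_\ell(s)\le as_i+bs_j+C(1+a+b)\ell^{-1/2}$. In particular, $\sigma_\ell(s)\le C\ell^{-1/5}$ if $\min_is_i\le\ell^{-1/4}$.
\end{lem}

\begin{proof}
Give weight $e^{-a}$ to each marked $i$-edge and $e^{-b}$ to each marked $j$-edge. We claim that the total weight of all possible markings of these edges in $Q_\ell$ is at most $2^{O(\ell^{d-1})}$. For $d=1$ this is the binomial theorem. For $d\ge2$, each parallelogram spanned by $u_i,u_j$ satisfies
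\[
\chi_i(z)+\chi_j(z+u_i)=\chi_j(z)+\chi_i(z+u_j).
\]
Given the two values on the left, the choices for the two on the right have total weight $1$, $e^{-a}+e^{-b}$ or $e^{-a-b}$, so at most $1$. Process the parallelograms in increasing order of a linear form equal to $1$ on $u_j$ and $-1$ on $u_i$. All but $O(\ell^{d-1})$ edges are chosen in this way, and the claim follows.

If $|H-\pi_s|\le\sqrt\ell$, telescoping shows that $H$ has $s_i\ell^d+O(\ell^{d-1/2})$ marked $i$-edges, and similarly for $j$. Also, $H$ is determined by $\chi_i$ and $O(\ell^{d-1})$ boundary values. This gives the first assertion. For the second take $e^{-a}=\ell^{-1/4}$.
\end{proof}

For a translate $Q$ of $Q_\ell$, let $\partial Q$ be the set of its sites $z$ with some $z\pm u_i\notin Q$.

\begin{lem}\label{lem:patch}
Let $\psi$ be admissible on $\R^d$, and suppose that on $Q$ it is within $O(1)$ of an affine function of slope $s$. Then at least $\exp(\ell^d(\sigma_\ell(s)-C\ell^{-1/5}))$ height functions on $Q$ are within $C\sqrt\ell$ of $\psi$ and equal $\lfloor\psi\rfloor$ on $\partial Q$.
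\end{lem}

Such \emph{patches}, on disjoint cubes, can be inserted independently into $\lfloor\psi\rfloor$. The result is a height function, because no edge leaving a cube is changed.

\begin{proof}
If $\min s_i\le\ell^{-1/4}$, the function $\lfloor\psi\rfloor$ alone suffices by Lemma~\ref{lem:ent}. Otherwise, with the convention $y_D=0$,
\begin{equation}\label{strict}
\rho(y)-\pi_s(y)=\sum_{i\le D}s_i\Big(y_i-\min_{j\le D}y_j\Big)\ge\ell^{-1/4}|y|_\infty.
\end{equation}
Consider the height functions
\[
H^+(z)=\min_{y\in\partial Q}\big(\lfloor\psi(y)\rfloor+\rho(z-y)\big),\qquad
H^-(z)=\max_{y\in\partial Q}\big(\lfloor\psi(y)\rfloor-\rho(y-z)\big).
\]
We have $H^-\le\lfloor\psi\rfloor\le H^+$, with equality on $\partial Q$. By~\eqref{strict}, both differ from $\psi(z)$ by at least $\ell^{-1/4}{\rm dist}(z,\partial Q)-C$.

Translate the functions counted by $\sigma_\ell(s)$ to $Q$, and add a fixed integer to bring them within $\sqrt\ell+C$ of $\psi$. Replace each $H$ by $\max(H^-,\min(H,H^+))$. The result lies between $H$ and $\lfloor\psi\rfloor$, so it is a patch. It agrees with $H$ outside a boundary layer of $O(\ell^{d-1/4})$ sites, so it has at most $(2\sqrt\ell+1)^{O(\ell^{d-1/4})}$ preimages.
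\end{proof}

Applying~\eqref{KL} to indicator functions gives
\begin{equation}\label{concave}
\mathcal N_\ell(\varphi,r)\,\mathcal N_\ell(\varphi',r)\le\mathcal N_\ell\big(\tfrac12(\varphi+\varphi'),r+\tfrac12\big)^2.
\end{equation}
Let $L=\ell^2$. For $H$ on $Q_L$ and $i\le d$, let $\bar s_i(H)$ be $L^{-d}$ times the number of marked $i$-edges.

\begin{lem}\label{lem:flat}
For $s\in\Sigma$, the number of height functions on $Q_L$ with $H(0)=0$ and $\max_{i\le d}|\bar s_i(H)-s_i|=O(1/\ell)$ is at most $\exp(L^d(\sigma_\ell(s)+C\ell^{-1/5}))$.
\end{lem}

\begin{proof}
Group these functions by their values on a subgrid of mesh $\lfloor\sqrt\ell/8\rfloor$. There are at most $\exp(CL^d\ell^{-1/5})$ classes, and two functions in one class differ by at most $r=\sqrt\ell/4$. Extend every $H$ to $\Z^d$ by $\min_{y\in Q_L}(H(y)+\rho(\cdot-y))$, which does not increase differences.

Fix a class and a member $\varphi$. For $w\in Q_\ell$, the cubes $u+Q_\ell$ with $u\in w+\ell Q_\ell$ cover all but $d\ell L^{d-1}$ sites of $Q_L$. So the class has size at most
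\[
(2r+1)^{d\ell L^{d-1}}\prod_{u\in w+\ell Q_\ell}\mathcal N_\ell(\varphi(u+\cdot),r).
\]
Take the geometric mean over $w$, so that $u$ runs over $Q_L$. Since $|Q_L|$ is a power of $2$, we can iterate~\eqref{concave}. The geometric mean of the products is then at most $\mathcal N_\ell(\bar\varphi,r+d\log_2\ell)^{\ell^d}$, where $\bar\varphi=L^{-d}\sum_{u\in Q_L}\varphi(u+\cdot)$.

For $z\in Q_\ell$ we have $\bar\varphi(z)-\bar\varphi(z+e_i)=s_i+O(1/\ell)$. Hence $\bar\varphi$ is within $O(1)$ of $\pi_s$ plus an integer, and the last bound is at most $\exp(L^d\sigma_\ell(s))$.
\end{proof}

Lemma~\ref{lem:patch} with $\psi=\pi_s$ and Lemma~\ref{lem:flat} give
\[
\sigma_\ell(s)-C\ell^{-1/5}\le\sigma_L(s)\le L^{-d}\log\mathcal N_L(\pi_s,2\sqrt L)\le\sigma_\ell(s)+C\ell^{-1/5}.
\]
Thus $\sigma$ exists and $|\sigma-\sigma_\ell|\le C\ell^{-1/5}$. With~\eqref{concave}, the same inequalities show that $\sigma$ is midpoint concave. By Lemma~\ref{lem:ent} it is bounded and tends to $0$ at the boundary of $\Sigma$. So $\sigma$ is nonnegative, concave and continuous.

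We also need a lower bound. For an integer $g\ge1$, every array $-g(x_1+\dots+x_d)+r_x$ with $r_x\in\{0,\dots,g-1\}$ is decreasing on $\Z^d$. Let $H(z)$ be the least $m$ such that $(z+m\one,m)$ is outside its diagram. This height function is within $O(g)$ of $\pi_s$, where $s=(g,\dots,g,1)/(1+dg)$. Its restriction to $Q_\ell$ determines $\ell^d/(1+dg)-O_g(\ell^{d-1})$ of the $r_x$. Therefore $\sigma(s)\ge(\log g)/(1+dg)$, and
\begin{equation}\label{inner}
K_*\supset\{x\ge0:\ g(x_1+\dots+x_d)+x_D<d\log g\}.
\end{equation}
The inclusion in~\eqref{geom} follows from Lemma~\ref{lem:ent}. It shows that a point of $K_*$ with one coordinate equal to $t\ge1$ has all its other coordinates at most $Ce^{-t/d}$. This gives $\mu(t)\le Ce^{-t}$ and $v<\infty$. The lower bound on $\mu$ follows from~\eqref{inner} with $g=\lceil e^{(t+2)/d}\rceil$.

\subsection{The variational problem}

A down-set $A\subset[0,\infty)^D$ is encoded by
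\[
\varphi_A(z)=\inf\{m\ge\rho(z):(z+m\one,m)\notin A\}.
\]
This function is admissible and at least $\rho$, and every such function arises in this way. We have $|A\triangle A'|=\int|\varphi_A-\varphi_{A'}|$. A diagram $K$ is determined by the height function $\varphi_K|_{\Z^d}$. Let $\mathcal S(A)=\int\sigma(s(z))\,dz$, where $s(z)$ is the slope of $\varphi_A$. Put $G(x)=x^2/(1+x)$; this function is increasing, $1$-Lipschitz, and at least $x-1$.

\begin{lem}\label{lem:wulff}
We have $\mathcal S(K_*)=Dv/d$, and every down-set $A$ of finite volume satisfies
\[
\mathcal S(A)-|A|\le v/d-c\,G(|A\triangle K_*|).
\]
\end{lem}

\begin{proof}
Let $r(\omega)$ and $r_*(\omega)$ be the radial functions of $A$ and $K_*$ on the positive part of the unit sphere. On $\{\varphi_A=\rho\}$ the slope is almost everywhere a vertex of $\Sigma$, where $\sigma=0$. Elsewhere $x(z)=(z+\varphi_A(z)\one,\varphi_A(z))$ is a boundary point of $A$ in the open orthant. The map $z\mapsto\omega=x/|x|$ is injective there, with Jacobian $(x\cdot s)/|x|^D$.

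Since $r_*(\omega)\omega\notin K_*$, we have $d\,\sigma(s)\le(r_*/r)\,x\cdot s$. Hence
\[
\mathcal S(A)\le\frac1d\int r_*r^d\,d\omega .
\]
Equality holds for $A=K_*$. Indeed, the complement of $K_*$ in the orthant is convex, so $x(z)$ minimizes $x\cdot s(z)$ over it. By concavity of $\sigma$, the infimum of $x\cdot s$ over this complement is $d\,\sigma(s)$.

Put $a=r_*^D$ and $b=r^D$, so that $v=\int a/D$ and $|A|=\int b/D$. Then
\[
\frac vd-\mathcal S(A)+|A|\ge\frac1d\int\Big(\frac{a+db}D-a^{1/D}b^{d/D}\Big)\ge\frac1{dD}\int(\sqrt a-\sqrt b)^2 .
\]
The second step is the weighted AM--GM inequality for $\sqrt{ab}$ and $b$. By Cauchy--Schwarz, the right side is at least $c|A\triangle K_*|^2/(|A|+v)$.
\end{proof}

By the same change of variables and~\eqref{geom}, the region $|z|_\infty>R$ contributes $O(e^{-cR})$ to $\mathcal S(K_*)$.

\subsection{Bounds on partition functions}

Write $\varphi^L(z)$ for the mean of $\varphi$ over $z+[-L/2,L/2)^d$. If $\varphi\ge\rho$ is admissible, so is $\varphi^L$, and $\varphi^L\ge\rho$ because $\rho$ is convex. Moreover $|\varphi^L-\varphi|\le L$, and the slope of $\varphi^L$ is $(C/L)$-Lipschitz.

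\begin{lem}\label{lem:upper}
There are $c,\kappa>0$ such that
\[
\sum_K\exp\big(-\e|K|+c\,\e^{-d}G(\Delta_\e(K))\big)\le\exp\big(\e^{-d}(v/d+\e^\kappa)\big).
\]
\end{lem}

\begin{proof}
Let $\gamma=1/(80d)$, $M=\lceil\e^{-1-\gamma}\rceil$ and $\eta=\e^{\gamma/2}$. Put $B=[0,M)^D$ and $\Omega=[-2M,2M)^d$. Choose $\ell\in\mathcal L\cap[\e^{-1/8},\e^{-1/4}]$ and $L=\ell^2$. Then $M^d\ell^{-1/5}$ and $\e LM^d$ are both $O(\eta\e^{-d})$.

For $H$ on $Q_L$, let $\sigma^-(H)$ be the infimum of $\sigma$ over the slopes within $1/\ell$ of $\bar s(H)$. Since $\bar s$ takes at most $(L^d+1)^d$ values, Lemma~\ref{lem:flat} gives
\[
\sum_{H:\,H(0)=0}e^{-L^d\sigma^-(H)}\le e^{CL^d\ell^{-1/5}}.
\]

Suppose first that $K\subset B$, and let $s_K(z)$ be the slope of $\varphi_K^L$. It is within $O(1/L)$ of the value of $\bar s$ for $\varphi_K$ on the lattice points of $z+[-L/2,L/2)^d$. Fix $u\in[0,L)^d$. The restrictions of $\varphi_K$ to the cubes centered at $(u+L\Z^d)\cap\Omega$ determine $K$, and on each cube the additive constant has $O(M)$ possible values. Therefore
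\[
\sum_{K\subset B}\exp\Big(-L^d\sum_{z\in(u+L\Z^d)\cap\Omega}\sigma(s_K(z))\Big)\le e^{C\eta\e^{-d}} .
\]
Averaging over $u$ and using Jensen's inequality, we may replace the exponent by $-\int_\Omega\sigma(s_K)$.

Let $A$ be the down-set of $\varphi_K^L$, intersected with $[0,5M)^D$. Then $\mathcal S(A)\ge\int_\Omega\sigma(s_K)$ and $|A\triangle K|\le CLM^d$. Apply Lemma~\ref{lem:wulff} to $\e A$, noting that $\mathcal S(\e A)=\e^d\mathcal S(A)$ and $|\e A|\le v+1+G(\Delta_\e(A))$. For a constant $c\le1/2$ we obtain
\begin{equation}\label{inbox}
\sum_{K\subset B}\exp\big(-(1-\eta)\e|K|+c\,\e^{-d}G(\Delta_\e(K))\big)\le\exp\big(\e^{-d}(v/d+C\eta)\big).
\end{equation}

For general $K$ we have $G(\Delta_\e(K))\le G(\Delta_\e(K\cap B))+\e^D|K\setminus B|$. So the term of $K$ in the lemma is at most $e^{-\eta\e|K|}$ times the term of $K\cap B$ in~\eqref{inbox}.

The diagram $K$ is determined by $K\cap B$ and its maximal cells outside $B$. Distinct maximal cells lie on distinct lines in each coordinate direction, so $|K|\ge D^{-1}\sum_{x\text{ maximal}}|x|_1$, as in~\cite{Yel}. The sum over $K$ with $K\cap B$ given thus costs a factor at most $\prod_{x\notin B}(1+e^{-\eta\e|x|_1/D})$. This is at most $2$, since $\eta\e M\ge\e^{-\gamma/2}$.
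\end{proof}

We prove the matching lower bound for a thin stack of nested diagrams, as needed in Section~\ref{sec:thin}.

\begin{lem}\label{lem:lower}
For $\delta\in(0,1/2]$ and $r\ge0$ there is $\kappa>0$ with the following property. If $P\subset\N^r\cap[0,\e^{\delta-1}]^r$ is a nonempty down-set, then the sum of $e^{-\e|K|}$ over the finite down-sets $K$ of $\N^D\times P$ is at least $\exp(|P|\e^{-d}(v/d-\e^\kappa))$.
\end{lem}

\begin{proof}
Choose $\ell\in\mathcal L\cap[\e^{-\delta/4},\e^{-\delta/2}]$ and $L=\ell^2$. Let $M\asymp\e^{-1-\delta/(40d)}$ be a multiple of $\ell$. Put $\psi=\varphi_{K_*/\e}^L$. On any cube of side $\ell$, this function is within $O(1)$ of its tangent at any point of the cube.

Tile $[-M,M)^d$ by such cubes and insert patches. This gives a family $\mathcal H$ of height functions, all within an integer $w=O(\sqrt\ell)$ of $\psi$. By Lemma~\ref{lem:patch}, Jensen's inequality for $\sigma$, and the remark after Lemma~\ref{lem:wulff},
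\[
\log|\mathcal H|\ge\e^{-d}\mathcal S(K_*)-O(\e^{-d+\delta/40}).
\]

Choose $H_y\in\mathcal H$ independently for $y\in P$. The functions
\[
H_y+2w\Big(1+\max_{y'\in P}|y'|_1-|y|_1\Big)
\]
are at least $\rho$ and decrease with $y$. Their down-sets, intersected with $[0,5M)^D$, are the layers of a down-set of $\N^D\times P$, from which all the $H_y$ can be recovered. Each layer has volume at most
\[
\e^{-D}v+CM^d(L+w\e^{\delta-1})=\e^{-D}\big(v+O(\e^{\delta/40})\big).
\]
Since $\mathcal S(K_*)-v=v/d$, the lemma follows.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:shape}]
Take $P$ to be a point and let $\kappa$ be the smaller exponent in the last two lemmas. They give $\log Z(\e)=\e^{-d}(v/d+O(\e^\kappa))$. They also show that $\Delta_\e\le\e^{\kappa/3}$ with overwhelming $\Q_\e$-probability.

Now let $\e=\e_n$, so that $n\e=v\e^{-d}$. The upper bound in~\eqref{logp} follows from $p(n)\le e^{n\e}Z(\e)$. For the lower bound take $\e'=\e(1+C\e^{\kappa/3})$ with $C$ large. With $\Q_{\e'}$-probability at least $1/2$, we have $|K|\in[n',n]$, where $n'=n(1-C'\e^{\kappa/3})$. Since $p$ is nondecreasing, $(n+1)p(n)e^{-\e'n'}\ge Z(\e')/2$. This proves~\eqref{logp} with exponent $\kappa/3$.

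Finally, this bound and Lemma~\ref{lem:upper} give
\[
\P_n(\Delta_\e>\e^{\kappa/7})\le\exp\big(C\e^{-d+\kappa/3}-c\,\e^{-d+2\kappa/7}\big).
\]
Rename $\kappa/7$ as $\kappa$.
\end{proof}

\section{Proof of Proposition~\ref{prop:thin}}\label{sec:thin}

We first work under $\Q_\e$ and then transfer the result to $\P_n$.

\subsection{The $q^{\rm volume}$ measure}

\begin{lem}\label{lem:fins}
Let $1\le k\le D$. For every $\theta>0$ there is $\delta\in(0,1/2]$ such that the following event has $\Q_\e$-probability $O(\exp(-\e^{-1/2}))$: some cell $x\in K$ has $x_D\ge\theta\e^{-1}\log(1/\e)$ and at least $k$ of $x_1,\dots,x_d$ are at least $\e^{\delta-1}$.
\end{lem}

\begin{proof}
We use downward induction on $k$. For $k=D$ the event is empty. Let $k\le d$. By symmetry we may take the large coordinates to be $x_1,\dots,x_k$.

Let $\delta_1$ be given by the case $k+1$ with $\theta/2$. We will use Lemmas~\ref{lem:upper} and~\ref{lem:lower} for \emph{$k$-dimensional} partitions, the latter with $\delta_1$ and $r=d-k$. Let $\kappa<1/4$ be an exponent valid in both. Fix an integer $J>2d/\kappa$, and then
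\[
0<\delta<\min\Big(\delta_1,\frac{\kappa}{8k},\frac{\theta}{6Jk}\Big),\qquad b=\Big\lfloor\frac{\e^{\delta-1}}{3J}\Big\rfloor,\qquad T=\Big\lfloor\frac{\theta\log(1/\e)}{3J\e}\Big\rfloor .
\]
For $0\le j\le J$ put $b_j=(J+j)b$ and $h_j=(2J+j)T$, and define
\[
R_j=\{x:x_1,\dots,x_k\ge b_j,\ x_D\ge h_j\},\qquad
P_j=\{y\in\N^{d-k}:(b_j,\dots,b_j,y,h_j-1)\in K\}.
\]
The down-sets $P_j$ decrease with $j$. By the induction hypothesis we may assume that $P_0\subset[0,\e^{\delta_1-1}]^{d-k}$. It suffices to show that $P_J$ is empty.

Condition on $K\setminus R_j$. This determines $P_j$, which we assume nonempty and inside the same box. After translation, $K\cap R_j$ is a down-set of $\N^{k+1}\times P_j$ with weight $e^{-\e|\cdot|}$, conditioned to lie in a fixed set. That is a decreasing event. By FKG we may drop it when bounding the probability of an increasing event.

Let $K_y$, $y\in P_j$, be the layers of the unconditioned down-set. Bound its partition function from below by Lemma~\ref{lem:lower}. In the numerator, ignore the nesting and apply Lemma~\ref{lem:upper} to each layer. This gives
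\[
\mathbb E\exp\Big(c\,\e^{-k}\sum_yG(\Delta_\e(K_y))\Big)\le\exp\big(2|P_j|\e^{-k+\kappa}\big),
\]
where $\Delta_\e$ refers to the Wulff body in $\R^{k+1}$. Hence $\sum_yG(\Delta_\e(K_y))\le C|P_j|\e^\kappa$, except with probability at most $\exp(-\e^{-3/4})$.

Now $y\in P_{j+1}$ means that $K_y$ contains $(b,\dots,b,T-1)$. In that case $\e K_y$ contains the box $[\e b/2,\e b)^k\times[\e T/2,\e T)$. By~\eqref{geom} and $\delta<\theta/(6Jk)$, this box misses the Wulff body. So $G(\Delta_\e(K_y))\ge c\,\e^{2k\delta}$.

Thus the increasing event $|P_{j+1}|>\e^{\kappa/2}|P_j|$ has conditional probability at most $\exp(-\e^{-3/4})$. Since $|P_0|\le\e^{-d}$, after $J$ steps nothing is left.
\end{proof}

\subsection{A rough ratio bound}

Proposition~\ref{prop:shape} only shows that $\Q_{\e_n}(|K|=n)\ge\exp(-C\e_n^{-d+\kappa})$, which is far too weak to transfer Lemma~\ref{lem:fins}. We will instead compare $\P_n$ with $\Q_{\e'}$ for a smaller $\e'$, using the following bound.

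\begin{lem}\label{lem:rough}
There is $c\in(0,1]$ such that, for large $n$ and $\e=\e_n$,
\[
p(m-j)\le\exp(\e^{-1/4}-c\,\e j)\,p(m)\qquad\text{for all }0\le j\le m\le n.
\]
\end{lem}

\begin{proof}
For $\beta\in(1/D,1)$, let $(H_\beta)$ be the statement of the lemma with $\e^{1-D\beta}$ in place of $\e^{-1/4}$ and with $c$ depending on $\beta$. The main term of~\eqref{logp} is concave and has derivative $\e$ at $n$. So $(H_\beta)$ holds for $\beta>1-\kappa/D$. We show that
\[
(H_\beta)\Longrightarrow(H_{\beta'})\qquad\text{whenever}\qquad 1>\beta'>\beta_1:=\max\Big(\frac1D,\ \beta-\frac{1-\beta}d\Big).
\]
Finitely many such steps reach $\beta=5/(4D)$, which is the lemma.

Fix $\beta_1<\beta_2<\beta_3<\beta'$ and put $b_0=\lceil\e^{-\beta_2}\rceil$. Then both $b_0^d/\e^{1-D\beta}$ and $\e b_0^D$ grow like positive powers of $1/\e$. Let $m\le n$.

\emph{Step 1: for a large constant $A$, at least half of the partitions of $m$ have $\Lambda_{b_0\one}<A\e^{-1}\log(1/\e)$.}

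View $\Lambda$ as the nested sequence of layers $\lambda_h=\{x:\Lambda_x\ge h\}$, $h\ge1$, and put $N_h=|\lambda_h|$. Let $k=\lceil2/(c\e)\rceil$, with $c$ from $(H_\beta)$. If the inequality fails, then $b_0^d\le N_h\le n$ for all $h\le A\e^{-1}\log(1/\e)$. For large $A$, this range contains an interval $[h,h+2k]$ with $N_h\le2N_{h+2k}$.

Delete the layers $\lambda_{h+1},\lambda_{h+3},\dots,\lambda_{h+2k-1}$. What remains is a partition of $m-j$, where $j\ge kN_{h+2k}\ge kb_0^d$. Each deleted layer lies between its two neighbors. So, given $h$, the number of preimages is at most $2^{N_h-N_{h+2k}}\le2^{j/k}\le e^{c\e j/2}$. By $(H_\beta)$, the proportion of exceptional partitions is at most
\[
A\e^{-1}\log(1/\e)\sum_{j\ge kb_0^d}\exp\big(\e^{1-D\beta}-c\,\e j/2\big)=o(1).
\]

\emph{Step 2: there is an integer $1\le J\le C\e^{-D\beta_3}$, depending on $m$, with $p(m+J)\ge e^{c'\e J}p(m)$.} Here $c'>0$ does not depend on $m$ or $n$.

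There are $\asymp\log(1/\e)$ scales $b=2^ib_0$ below $\e^{-\beta_3}$. By Step 1 and pigeonholing, for one of them the set $\mathcal A$ of partitions of $m$ with
\begin{equation}\label{shell}
\Lambda_{b\one}-\Lambda_{2b\one}\le C/\e
\end{equation}
has at least $p(m)/(C\log(1/\e))$ elements.

Let $X$ be the set of $x\in\{b+1,\dots,2b-1\}^d$ with $|x|_1$ even. No two sites of $X$ are adjacent, and~\eqref{shell} involves no site of $X$. Given $\Lambda$ off $X$, and ignoring the volume, the entries $\Lambda_x$ for $x\in X$ range independently over intervals with
\[
g_x\le1+\Lambda_{x-e_1}-\Lambda_{x+e_1}
\]
elements. Telescoping along $e_1$ and using~\eqref{shell} gives $\sum_Xg_x\le Cb^{d-1}/\e$. By Cauchy--Schwarz,
\[
\prod_{x\in X}(1+2/g_x)\ge\exp\Big(\sum_X1/g_x\Big)\ge\exp(c\,\e b^D).
\]

Add the decreasing function $u(x)=\max(2db-|x|_1,0)$ to the entries off $X$. This operation is injective. The interval at each $x\in X$ is shifted by $u(x)$ and gains one element at each end. The uniform laws on the old and new intervals can be coupled so that the new value exceeds the old by at most $u(x)+1$.

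Put $J=\sum_xu(x)+|X|\asymp b^D$. By the coupling, the proportion of new fillings of $X$ with total volume at most $m+J$ is at least the proportion of old fillings with total volume $m$. Summing over the entries off $X$,
\[
(m+J+1)\,p(m+J)\ge\sum_{i\le m+J}p(i)\ge e^{c\e b^D}|\mathcal A|.
\]
Since $\e b^D$ is at least a positive power of $1/\e$, the polynomial factors are absorbed. This proves Step 2.

Finally, start at $m-j$ and apply Step 2 repeatedly, stopping just before $m$ would be exceeded. As $p$ is nondecreasing, we get $p(m)\ge\exp(c'\e(j-C\e^{-D\beta_3}))\,p(m-j)$. This implies $(H_{\beta'})$.
\end{proof}

\subsection{The uniform measure}

Let $\e=\e_n$ and $\e'=c\e/2$, with $c$ from Lemma~\ref{lem:rough}. Let $\mathcal E$ be an increasing set of diagrams. Apply~\eqref{AD} with
\[
f(K)=1_{\{K\in\mathcal E,\,|K|=n\}},\quad g(K)=e^{-\e'|K|},\quad h(K)=e^{\e'(n-|K|)}1_{\{|K|\le n\}},\quad k(K)=e^{-\e'|K|}1_{\{K\in\mathcal E\}}.
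\]
The hypothesis holds because $|K\cap K'|+|K\cup K'|=|K|+|K'|$. We obtain
\begin{equation}
\P_n(\mathcal E)\le\Q_{\e'}(\mathcal E)\sum_{j=0}^n\frac{p(n-j)}{p(n)}e^{\e'j}\le C\e^{-1}\exp(\e^{-1/4})\,\Q_{\e'}(\mathcal E).
\end{equation}
The event excluded in Proposition~\ref{prop:thin} is increasing. Apply Lemma~\ref{lem:fins} at $\e'$, with $k=1$ and with $c\theta/4$ in place of $\theta$, and halve the resulting $\delta$. The event then has $\Q_{\e'}$-probability $O(\exp(-\e^{-1/2}))$. This proves Proposition~\ref{prop:thin}.\qed

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:boltz} and~\ref{thm:ratio}}\label{sec:tip}

We begin with two lemmas on a fixed down-set $\lambda\subset\N^d$ with $N\ge1$ elements. In both, $f$ is uniform among the decreasing maps $\lambda\to\N$ with sum $V\ge1$, and $\tau=V/N$. Let $e(\lambda)$ be the number of linear extensions of $\lambda$.

\begin{lem}\label{lem:step}
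Suppose that chains in $\lambda$ have at most $k$ elements, and let $k/\tau\le\alpha\le1$. With probability at least $1-CVe^{-\alpha N}$,
\[
\big|N^{-1}\#\{x:f(x)\ge j\}-e^{-j/\tau}\big|\le C\sqrt\alpha\qquad\text{for all }j\in\N.
\]
The constant $C$ is absolute.
\end{lem}

\begin{proof}
We may assume $\alpha N\ge1$. Let $O\subset[0,\infty)^\lambda$ be the cone of decreasing real maps. If $S$ is invariant under permutations of the coordinates, then $|O\cap S|=|S|\,e(\lambda)/N!$. Write $S_V=\{y\ge0:\sum y_x\le V\}$.

Rounding down sends $O\cap S_V$ to decreasing integer maps with sum at most $V$. The number of such maps with a given sum is nondecreasing in the sum. So there are at least $|O\cap S_V|/(V+1)$ choices for $f$.

Let $w(x)<k$ be the size of the longest chain strictly above $x$. The cubes $f+w+[0,1)^\lambda$ are disjoint and lie in $O\cap S_{V+kN}$. Their points $y$ satisfy $f\le y<f+k$. Let $\mathcal B$ be the symmetric set of $y$ for which
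\[
\sup_{u\ge0}\big|N^{-1}\#\{x:y_x\ge u\}-e^{-u/\tau}\big|>C_1\sqrt\alpha .
\]
If $f$ violates the conclusion with constant $C_1+1$, its cube lies in $\mathcal B$. So the probability of this event is at most $(V+1)(1+\alpha)^N\P(U\in\mathcal B)$, where $U$ is uniform on $S_{V+kN}$.

Write $U=(V+kN)(E_1,\dots,E_N)/(E_1+\dots+E_{N+1})$. Apply Bernstein's inequality to the denominator and the Dvoretzky--Kiefer--Wolfowitz inequality to the empirical distribution of the $E_i$. For large $C_1$ they give $\P(U\in\mathcal B)\le Ce^{-2\alpha N}$.
\end{proof}

\begin{lem}\label{lem:top}
Suppose $N\to\infty$ and $N^3=o(V)$. Let $f_{(1)}\ge f_{(2)}\ge\cdots$ be the sorted values of $f$. Then $(f_{(k)}/\tau-\log N)_{k\ge1}$ converges to $(\xi_k)_{k\ge1}$ in finite-dimensional distributions, uniformly in $\lambda$.
\end{lem}

\begin{proof}
Let $a(V)$ and $a'(V)$ count the weakly and the strictly decreasing $N$-tuples in $\N$ with sum $V$. We have
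\[
a'(V)\le\frac1{N!}\binom{V+N-1}{N-1}\le a(V),\qquad a'(V)=a\big(V-\tbinom N2\big).
\]
Hence $a'(V)/a(V)=1-O(N^3/V)\to1$.

Each strictly decreasing tuple is the sorted list of exactly $e(\lambda)$ maps $f$, and any other tuple of at most $e(\lambda)$. So the sorted list of $f$ is within $o(1)$ in total variation of a uniform strictly decreasing tuple. The same argument applies to a uniform composition of $V$ into $N$ nonnegative parts, with $N!$ in place of $e(\lambda)$.

The parts of such a composition are the gaps between $N-1$ uniformly placed bars. With probability tending to $1$, they can be coupled with $VE_i/(E_1+\dots+E_N)$ up to an error $O(N)=o(\tau)$. The denominator is $N+O(\sqrt N)$ in probability. The claim now follows from the classical limit law for the extremes of iid exponentials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\e=\e_n$. For $h\ge1$ put
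\[
\lambda_h=\{x:\Lambda_x\ge h\},\qquad N_h=|\lambda_h|,\qquad V_h=\sum_{j>h}N_j,\qquad\tau_h=V_h/N_h .
\]
The truncation $\min(\Lambda,h)$ determines $\lambda_h$ and $V_h$. Given it, $\Lambda-h$ is uniform among the decreasing maps $\lambda_h\to\N$ with sum $V_h$. The estimates in Steps 1--3 hold with overwhelming probability.

\emph{Step 1: the base of the tip.}
Fix a small $\theta\in(0,\kappa/10)$. Put $T=\theta\log(1/\e)$ and $h_0=\lceil T/\e\rceil+1$. By Proposition~\ref{prop:shape},
\begin{equation}\label{macro}
\e^DV_h=\mu(\e h)\big(1+O(\e^{\kappa/2})\big)\qquad\text{for }\e h\le4T.
\end{equation}
Since $N_h$ is nonincreasing, for every $j\ge1$ we have
\[
(V_{h_0}-V_{h_0+j})/j\le N_{h_0}\le V_{h_0-j}/j .
\]
Take $j$ to be a large constant multiple of $1/\e$ and use~\eqref{geom}. This gives $N_{h_0}\asymp\e^{-d+\theta}$ and $\tau:=\tau_{h_0}\asymp1/\e$, with constants independent of $\theta$. By Proposition~\ref{prop:thin}, there is $\delta\in(0,1/4)$ such that all chains in $\lambda_h$, $h\ge h_0$, have at most $d\e^{\delta-1}+1$ elements.

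\emph{Step 2: going up the tip.}
Suppose that at some level $h\ge h_0$ we have $\tau_h\asymp1/\e$ and $N_h\ge\e^{-1/3}/4$. Apply Lemma~\ref{lem:step} conditionally on $\min(\Lambda,h)$, with $\alpha=\e^{\delta/2}$. Then use $V_{h+j}=V_h-N_{h+1}-\dots-N_{h+j}$. For $0\le j\le\lceil1/\e\rceil$, both $N_{h+j}/N_h$ and $V_{h+j}/V_h$ equal
\[
e^{-j/\tau_h}\big(1+O(\e^{\delta/4})\big).
\]
In particular $\tau_{h+j}=\tau_h(1+O(\e^{\delta/4}))$. We iterate this over $O(\log(1/\e))$ consecutive blocks, which costs a factor $\log^2(1/\e)$ in the error. Thus
\begin{equation}\label{chain}
\frac{N_h}{N_{h_0}},\ \frac{V_h}{V_{h_0}}=e^{-(h-h_0)/\tau}\big(1+O(\e^{\delta/5})\big)
\quad\text{for all }h\ge h_0\text{ with }N_{h_0}e^{-(h-h_0)/\tau}\ge\tfrac12\e^{-1/3}.
\end{equation}
If $\theta$ is small enough, this range includes all $h\ge h_0$ with $\e h\le4T$.

\emph{Step 3: identifying the constants.}
The deterministic function $\Psi(t)=t+\log\mu(t)$ is bounded by~\eqref{geom}, and Lipschitz for $t\ge1$. Compare~\eqref{macro} with~\eqref{chain}. For some $\nu>0$, the function $\Psi$ is within $O(e^{-\nu T})$ of an affine function on $[T,4T]$, of slope $1-1/(\e\tau)$.

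The values $T=\theta\log(1/\e_n)$ have gaps tending to $0$. So for every large real $T$, the function $\Psi$ is within $O(e^{-\nu T})$ of an affine function on $[T,3T]$. Call its slope $a(T)$. The windows for $T$ and $2T$ overlap, so $a(2T)-a(T)=O(e^{-\nu T})$. Also $a(T)\to0$, because $\Psi$ is bounded. Hence $a(T)=O(e^{-\nu T})$, and $\Psi$ oscillates by $O(Te^{-\nu T})$ on $[T,3T]$.

It follows that $\Psi(t)$ converges exponentially fast to a finite limit. This proves that $c_d$ exists and lies in $(0,\infty)$. It also shows that $\e\tau=1+O(\e^c)$. Now put $h_1=\lfloor\e^{-1}\log(c_d\e^{-d+1/3})\rfloor$. By~\eqref{macro} and~\eqref{chain},
\begin{equation}\label{final}
N_{h_1}=c_d\e^{-d}e^{-\e h_1}(1+O(\e^c))\sim\e^{-1/3},\qquad\e\tau_{h_1}=1+O(\e^c).
\end{equation}

\emph{Step 4: the limit.}
The measure $\P_n$ is invariant under permutations of the $D$ axes. So Proposition~\ref{prop:thin} and~\eqref{final} hold along each axis. Condition on $K\cap[0,h_1)^D$. By Proposition~\ref{prop:thin}, with overwhelming probability the cross-sections of this set at $x_i=h_1-1$, $1\le i\le D$, are pairwise disjoint. The rest of $K$ then consists of $D$ disjoint tips, one over each cross-section. Given also their volumes, the tips are independent uniform decreasing maps.

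By~\eqref{final}, each tip has $N^3\asymp\e^{-1}$ and $V\asymp\e^{-4/3}$, so Lemma~\ref{lem:top} applies. For the $i$-th tip, $Y^{(i)}_k=h_1+f_{(k)}$ for $k\le N$. Finally, \eqref{final} gives
\[
\e Y_k^{(i)}-\log(c_d\e^{-d})=(1+o(1))\big(f_{(k)}/\tau_{h_1}-\log N_{h_1}\big)+o(1),
\]
where $\tau_{h_1}$ and $N_{h_1}$ refer to that tip. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boltz}]
Conditionally on $|K|=n$, the measure $\Q_\e$ is $\P_n$. By Proposition~\ref{prop:shape}, $\e_{|K|}=\e(1+O(\e^\kappa))$ with overwhelming probability. Replacing $\e_{|K|}$ by $\e$ thus changes each term of~\eqref{seq} by $O(\e^\kappa\log(1/\e))$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Subtracting $k$ from $\Lambda_0$ shows that $\P_n(Y_1-Y_2\ge k)=p(n-k)/p(n)$. Since $\xi_1-\xi_2$ is a standard exponential, Theorem~\ref{thm:main} gives
\begin{equation}\label{meso}
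p(n+\lfloor t/\e_n\rfloor)/p(n)\to e^t
\end{equation}
for $t<0$. By monotonicity of $p$, the same then holds for all real $t$, and $p(n+1)/p(n)\to1$.

The difference $p'(n)=p(n)-p(n-1)$ counts the partitions of $n$ with $Y_1=Y_2$. We claim that $p'(n+k)\ge p'(n)$ for $k\ge2$. Order the sites of $\N^d$ by decreasing $\Lambda$, breaking ties by a fixed linear extension of $\N^d$. Add $1$ at the first $k$ sites. The result is a partition which induces the same ordering and still has $Y_1=Y_2$. So this map is an injection, and the claim follows.

Thus $p'(n)$ lies between the averages of $p'(n-k)$ and of $p'(n+k)$ over $2\le k\le t/\e_n$. By~\eqref{meso}, every limit point of $p'(n)/(\e_np(n))$ lies in $[(1-e^{-t})/t,\ (e^t-1)/t]$. Let $t\to0+$.
\end{proof}

\section{Conclusion}\label{sec:concl}

The Gumbel end of the interpolation in~\cite{BO} does not depend on integrability. It comes from the symmetry between linear extensions, and it holds in every dimension. Several questions remain open.
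\begin{itemize}
\item Can $c_d$ be evaluated for $d\ge3$? It equals $1$ for $d=1,2$, but our proof only gives its existence and positivity.
\item A weight $q^{\alpha\,{\rm trace}}$ on the diagonal entries breaks the symmetry used in Section~\ref{sec:tip}. For $d=2$ it produces the Bessel kernel and, as $\alpha\to\infty$, the Tracy--Widom law. What replaces these for $d\ge3$?
\item The Muttalib--Borodin weights of~\cite{BO} use different values of $q$ on the two sides of the diagonal. Their analogues for $d\ge3$ would require a replacement for Lemma~\ref{lem:wulff} as well.
\end{itemize}

\end{document}
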